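\documentclass[amsthm]{elsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathcal I}
\newcommand{\T}{\mathcal T}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\ep}{\epsilon}
\newcommand{\jx}{\langle\xi\rangle}

\begin{document}
\begin{frontmatter}
\title{Bertrand's Theorem Without Symmetry: Rigidity of the Kepler Problem on Riemannian Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a particle moving on a smooth Riemannian manifold of dimension $n\ge2$ under a potential with a Newtonian singularity. Neither the metric nor the potential is assumed to be symmetric or analytic. We prove that if the manifold is complete and all bounded non-singular orbits are closed, then it is a Euclidean space, a sphere or a hyperbolic space, and the potential is the Kepler potential of that space. If only the orbits below some energy are closed, the same conclusion holds on the potential well that they fill. The proof regularizes the collision and then derives the conservation of angular momentum from an injectivity theorem for integrals along the orbits.
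\end{abstract}

\begin{keyword}
Bertrand's theorem \sep Kepler problem \sep regularization \sep spaces of constant curvature \sep ray transform
\end{keyword}
\end{frontmatter}

\section{Introduction}

The question of which force laws produce closed orbits goes back to Bertrand. He showed in 1873 that, in Euclidean space, the potentials of Newton and Hooke are the only central ones whose bounded non-singular orbits are all closed \cite{Bertrand}. On spheres and hyperbolic spaces the role of Newton's potential is played by the cotangent and the hyperbolic cotangent of the distance. The closing of their orbits is one of the main arguments for taking them as the law of gravitation in those spaces (see \cite{Diacu,KH}). Darboux posed the question on surfaces of revolution \cite{Darboux}, and the rotationally symmetric case is now well understood \cite{Perlick,S08,BEHR,ZKF}. Santoprete \cite{S09} examined the Kepler problem on surfaces of revolution of positive constant curvature with conical poles. He found integrals of Runge--Lenz type and determined the cone angles for which the collision is block regularizable.

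All these works assume that the metric and the potential are invariant under rotations about the center, which reduces the problem to one degree of freedom. For potentials of Hooke's type this assumption cannot be dropped. Sums of one-dimensional isochronous potentials with equal periods already give an infinite-dimensional family of systems with closed orbits. The classifications of superintegrable systems, beginning with \cite{Fris}, do without symmetry but postulate integrals that are polynomial in the momenta. The closest result we know that assumes neither concerns magnetic flows. On closed surfaces of positive genus, Asselle and Lange \cite{AL} characterized constant curvature and constant field by the periodicity of the flow at every energy.

In this paper we show that for Newton's singularity the symmetry is a consequence of the closing of the orbits. Let the metric be any smooth one, in any dimension $n\ge2$. Let the potential have the form $-a/r+b$ near a point, where $r$ is the distance from that point, $a>0$, and $a,b$ are smooth. \emph{If the non-singular orbits of low energy are closed, then near that point the curvature is constant and the potential is the Kepler potential} (Theorem \ref{local}). \emph{If the manifold is complete and all bounded non-singular orbits are closed, then the system is the Kepler problem on Euclidean space, a sphere or a hyperbolic space} (Theorem \ref{global}). To our knowledge this is new even for smooth perturbations of the potential $-1/|x|$ in the Euclidean plane.

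The proof has three steps. First, Moser's regularization and theorems of Wadsley, Weinstein and Bottkol show that the orbits close after one revolution.

Second, we consider the angular momentum, defined in normal coordinates. It is not known to be conserved, but it returns to its initial value after a period, so the torque has integral zero on every closed orbit. Linear conditions of this kind are familiar from the theory of Zoll metrics \cite{Guillemin}. Our main task is to show that this one forces the torque to vanish. Near its highest point, an orbit that almost stops is close to a free fall, and a steep weight makes the rest of the orbit negligible. The use of exponential weights to invert a ray transform is due to Uhlmann and Vasy \cite{UV}. It was extended to tensors in \cite{SUV} and put in semiclassical form in \cite{Vasy}. Those theorems concern geodesics in dimension at least three and do not cover a collision. We give a direct proof that uses all energies at once and includes surfaces.

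Third, once the symmetry is known, Bertrand's own computation identifies the system.

Section 2 contains the equations and the definitions. In Section 3 we regularize the collision, and in Section 4 we study the periods. Section 5 shows that the torque vanishes to infinite order at the center. In Section 6 we describe the slow orbits, and in Section 7 we prove the injectivity theorem. Section 8 derives the symmetry and determines the metric and the potential. The main theorems are proved in Section 9. The last section discusses orbifolds and cones.

\section{Equations of Motion}

Let $(M,g)$ be a connected Riemannian manifold of dimension $n\ge2$. Smooth always means $C^\infty$. A potential is a continuous function $V:M\to[-\infty,+\infty]$ that is smooth wherever it is finite. The equations of motion and the energy are
\[
\dot x=v,\qquad \frac{Dv}{dt}=-\nabla V,\qquad H=\tfrac12|v|^2+V.
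\]
An orbit is \emph{non-singular} if it exists for all times in the set where $V$ is finite. It is \emph{bounded} if it stays in a compact subset of $M$. Fix $o\in M$ and let $r$ be the distance from $o$.

\begin{definition}
The potential has a \emph{Newtonian singularity} at $o$ if near $o$
\begin{equation}\label{newton}
V=-\frac{a}{r}+b,
\end{equation}
where $a$ and $b$ are smooth and $\gamma=a(o)>0$.
\end{definition}

We assume this throughout, and in the proofs we choose the unit of time so that $\gamma=1$. The \emph{well} $\Omega_E$ is the connected component of $\{V<E\}$ that contains $o$.

For $K\in\R$ let $f_K$ solve $f''=-Kf$ with $f(0)=0$ and $f'(0)=1$. The Kepler problem in curvature $K$ is given in polar coordinates by
\begin{equation}\label{model}
g=dr^2+f_K(r)^2\,d\sigma^2,\qquad V=-\gamma\,\frac{f_K'(r)}{f_K(r)}+c,
\end{equation}
where $d\sigma^2$ is the metric of the unit sphere and $c$ is a constant. Its bounded non-singular orbits are plane conics, on which $r$ is constant or oscillates once per revolution \cite{KH}. Its bounded singular orbits are radial segments between $o$ and a point of rest.

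\begin{definition}
A well is \emph{standard} if $\exp_o$ maps a ball of radius $R\le\infty$ diffeomorphically onto it, and $g$ and $V$ have the form (\ref{model}) there.
\end{definition}

\section{Regularization of the Vector Field}

Call an energy $E_0$ \emph{regular} if $\overline{\Omega}_{E_0}$ is a compact subset of a normal coordinate ball centered at $o$, and if $V$ is finite with $\partial V/\partial r>0$ on $\overline\Omega_{E_0}\setminus\{o\}$. The well is then star-shaped. Regular energies form an open set, which contains all sufficiently negative energies.

Fix a regular $E_0$. Adding a constant to $V$, we may assume $E_0<0$, and we put $\ep_0=-1/E_0$. On the closed well $V$ has the form (\ref{newton}), and $|V|$ and $|\nabla V|$ are comparable to $r^{-1}$ and $r^{-2}$.

Let $x$ be normal coordinates, $p$ the momenta and $L=x\wedge p$. By the Gauss lemma, $A^{ij}=g^{ij}-\delta^{ij}$ satisfies $A^{ij}x_j=0$. Put
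\[
R^{ikjl}=\partial_k\partial_lA^{ij}-\partial_i\partial_lA^{kj}-\partial_k\partial_jA^{il}+\partial_i\partial_jA^{kl}.
\]
Differentiating $A^{ij}x_j=0$ gives $x_kx_lR^{ikjl}=(x\cdot\partial)(x\cdot\partial+1)A^{ij}$. Since $A(0)=0$, it follows that
\[
A^{ij}(x)=x_kx_l\int_0^1t(1-t)R^{ikjl}(tx)\,dt.
\]
The array $R$ is antisymmetric in $i,k$ and in $j,l$. Hence $g^{ij}p_ip_j=|p|^2+Q_x(L,L)$, where $Q_x$ is a quadratic form that depends smoothly on $x$.

On the level $H=-1/\ep$, with $0<\ep\le\ep_0$, we replace $(x,p)$ by $(\ep x,\ep^{-1/2}p)$ and use the time $u$ given by
\begin{equation}\label{time}
dt=\ep^{1/2}r\,du .
\end{equation}
The motion becomes the Hamiltonian flow, on its zero level, of
\[
\mathcal H_\ep=|x|\Big(\tfrac12|p|^2+\tfrac{\ep^2}2Q_{\ep x}(L,L)+\ep\, b(\ep x)+1\Big)-a(\ep x).
\]
This also makes sense for $\ep=0$, where it describes the Euclidean Kepler problem.

Following Moser \cite{Moser}, we regard $p$ as a point of $S^n=\R^n\cup\{\infty\}$ and $x$ as a covector. Near $p=\infty$ we use the coordinates
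\[
p=P/|P|^2,\qquad x=|P|^2X-2(X\cdot P)P .
\]
Then $|x|=|P|^2|X|$, $|x||p|^2=|X|$ and $L=X\wedge P$. So $\mathcal H_\ep$ extends smoothly, jointly in $\ep$, across the sphere $\{P=0,\ |X|=2\}$, which represents the collisions. On this sphere $dP/du\neq0$, and elsewhere the vector field is non-zero because $\nabla V\ne0$.

Let $\Sigma_\ep$ be the completed level lying over the closed well. The $\Sigma_\ep$, $0\le\ep\le\ep_0$, form a smooth family of compact hypersurfaces without equilibria. They are all diffeomorphic to $\Sigma_0$, the unit cotangent bundle of $S^n$, and so they are connected. A \emph{rest point} is a point of $\Sigma_\ep$ where $p=0$.

\section{Periods of the Regularized Orbits}

We need two known results. The first is due to Wadsley \cite{Wadsley} (see also \cite[Appendix A]{Besse}), and applies here because Reeb orbits are geodesics of a suitable metric.

\begin{theorem}[Wadsley]\label{wadsley}
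If all orbits of a Reeb flow on a connected manifold, compact or not, are closed, then they have a common period.
\end{theorem}

The second is the finite-dimensional reduction of Weinstein \cite{Weinstein} and Bottkol \cite{Bottkol}. An account for contact forms is in \cite{AB}.

\begin{theorem}[Weinstein, Bottkol]\label{bottkol}
Let $\alpha_\ep$ be a smooth family of contact forms on a compact manifold. Suppose that all Reeb orbits of $\alpha_{\ep_1}$ are closed with the same minimal period. For $\ep$ near $\ep_1$ there are diffeomorphisms $\varphi_\ep$ and smooth functions $S_\ep$, continuous in $\ep$ in the $C^1$ topology, with $\varphi_{\ep_1}=\mathrm{id}$ and $S_{\ep_1}$ constant, that have the following property. If $z$ is a critical point of $S_\ep$, then $\varphi_\ep$ maps the orbit of $\alpha_{\ep_1}$ through $z$ onto a closed orbit of $\alpha_\ep$ of period $S_\ep(z)$.
\end{theorem}

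\begin{definition}
The level $\Sigma_\ep$ is \emph{Keplerian} if all its orbits are closed, their minimal period is a continuous function on $\Sigma_\ep$, and each orbit contains at most one rest point. A regular energy $E_0$ is \emph{admissible} if $\Sigma_\ep$ is Keplerian for $0\le\ep\le\ep_0$.
\end{definition}

The level $\Sigma_0$ is Keplerian, and so are the compact levels of (\ref{model}).

\begin{lemma}\label{open}
Let $\Sigma_{\ep_1}$ be Keplerian, and suppose that the non-singular orbits on all nearby levels are closed. Then the levels close enough to $\Sigma_{\ep_1}$ are Keplerian, and the minimal period is jointly continuous in $\ep$ and the initial point.
\end{lemma}

\begin{proof}
The form $-x\,dp$ is smooth on $T^*S^n$, and its integral over a closed orbit is $\oint p\,dx>0$. By averaging along the orbits of $\Sigma_{\ep_1}$ we can add to it an exact form that makes it positive on the vector field there, and hence on nearby levels. We obtain a smooth family of contact forms $\alpha_\ep$ whose Reeb orbits are our orbits. On $\Sigma_{\ep_1}$ the minimal Reeb period is continuous and divides a common period, so it is constant.

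We first show that the collision orbits on a nearby level are closed too. Let $\mathcal G\subset\Sigma_\ep$ be the interior of the set of periodic points. Each component of $\mathcal G$ has a common period, by Theorem \ref{wadsley}. Suppose that the closed set $B=\Sigma_\ep\setminus\mathcal G$ is not empty. The level is covered by countably many compact sets of two kinds:
\begin{itemize}
\item the sets of points with a period in $[1/k,k]$;
\item pieces of the flow-out of the collision sphere, each contained in a submanifold of dimension $n<2n-1$.
\end{itemize}
By Baire's theorem there is an open set $O$ such that $B\cap O$ is non-empty and lies in one of these sets. If the set is of the first kind, all points of $O$ are periodic. If it is of the second kind, shrink $O$ around a point of $B$ so that the complement of the submanifold in $O$ has at most two components. Each of them lies in a component of $\mathcal G$, so by continuity all points of $O$ are again periodic. In both cases $O\subset\mathcal G$, a contradiction.

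Thus the orbits of $\alpha_\ep$ have a common period. By Theorem \ref{bottkol}, $\max S_\ep$ and $\min S_\ep$ are periods of closed orbits, so their ratio is rational. The ratio is continuous in $\ep$ and equals $1$ at $\ep_1$. Therefore $S_\ep$ is constant, and $\varphi_\ep$ maps every orbit of $\Sigma_{\ep_1}$ onto an orbit of $\Sigma_\ep$. This gives the continuity of the period.

Finally, suppose that there were orbits with two rest points on levels tending to $\Sigma_{\ep_1}$. Along a subsequence both points would tend to the single rest point of a limit orbit, and the time between them would tend to zero modulo the period. This is impossible, since $dp/du\ne0$ at rest points.
\end{proof}

In Sections 5--8 the energy $E_0$ is admissible and $\Omega=\Omega_{E_0}\setminus\{o\}$. The symbol $\oint$ denotes an integral over one minimal period. By Lemma \ref{open} that period, measured in $u$, is continuous on the compact union of the $\Sigma_\ep$. The singular orbits form a set of measure zero.

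\section{The Torque Near the Center}

Let $Z$ be an infinitesimal rotation of the normal coordinates. The corresponding torque is
\begin{equation}\label{torque}
F_Z=\frac{d}{dt}\langle Z,v\rangle=h(v,v)+h_0,\qquad h=\tfrac12\mathcal L_Zg,\quad h_0=-ZV.
\end{equation}
Clearly $\oint F_Z\,dt=0$ on every non-singular orbit. Since $Z$ preserves $r$ and commutes with $\partial_r$, we also have
\begin{equation}\label{gauge}
h(\partial_r,\cdot)=0 .
\end{equation}

\begin{proposition}\label{flat}
Both $h$ and $h_0$ are $O(r^k)$ for every $k$.
\end{proposition}

\begin{proof}
We have $h(o)=0$ and $h_0=(Za)/r-Zb$. By Taylor's formula there are expansions $h\sim\sum_{k\ge1}h^{(k)}$ and $h_0\sim\sum_{k\ge1}h_0^{(k)}$, with $h^{(k)}$ homogeneous of degree $k$ and $h_0^{(k)}$ of degree $k-1$. Suppose that $k$ is the first index for which the two terms are not both zero.

Under the rescaling of Section 3 both terms are multiplied by $\ep^{k-1}$. Every Kepler ellipse of energy $-1$ is a limit of rescaled orbits, with convergent periods. Hence $h^{(k)}(v,v)+h_0^{(k)}$ has integral zero on every such ellipse.

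Use polar coordinates $(r,\theta)$ in the plane of the ellipse, and let $G=r^2\dot\theta$. By (\ref{gauge}),
\[
h^{(k)}(v,v)=A(\theta)\,r^{k-2}G^2,\qquad h_0^{(k)}=B(\theta)\,r^{k-1},
\]
where $A$ and $B$ are continuous and depend only on the plane. The ellipse is $r=G^2/\Delta$ with $\Delta=1+e\cos(\theta-\theta_0)$, and $dt=r^2d\theta/G$. So
\[
\int_0^{2\pi}\frac{A(\theta)\Delta+B(\theta)}{\Delta^{k+1}}\,d\theta=0\qquad\text{for all }\theta_0\text{ and all }0\le e<1 .
\]
For each $j\ge1$ the measure $\Delta^{-j}d\theta$, normalized to mass one, tends as $e\to1$ to the point mass at $\theta_0+\pi$, where $\Delta\to0$. Taking $j=k+1$ gives $B=0$, and then $j=k$ gives $A=0$. As the plane is arbitrary, $h^{(k)}=0$ and $h_0^{(k)}=0$, a contradiction.
\end{proof}

\section{A Geometric Description of the Slow Orbits}

On $\Omega$ put
\[
U=E_0-V,\qquad \nu=\frac{\nabla V}{|\nabla V|},\qquad \mu=\frac{U}{|\nabla V|}.
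\]
The length $\mu$ is comparable to $r$ near $o$, and to the distance from $\partial\Omega_{E_0}$ near that boundary. Around each $x_0\in\Omega$ we use the chart $y=(x-x_0)/\mu(x_0)$, with $y$ in a fixed small ball. The functions $\mu/\mu(x_0)$ and $U/U(x_0)$, their reciprocals, and the components of $g$ and $\nu$ in normal coordinates have $y$-derivatives of all orders bounded independently of $x_0$. Thus $\tilde g=\mu^{-2}g$ is a complete metric of bounded geometry on $\Omega$. From now on $dx$ denotes its volume element.

Let $\hbar>0$ be a small parameter. We introduce a new velocity and a new time,
\[
w=\frac{v}{\sqrt{\hbar U}},\qquad d\tau=\frac{|\nabla V|}{\sqrt{\hbar U}}\,dt .
\]
Norms and products of $w$ and $\nu$, and the measure $dw$, are taken with respect to $g$. The equations of motion become
\begin{equation}\label{slow}
\frac{dx}{d\tau}=\hbar\mu w,\qquad \frac{Dw}{d\tau}=-\nu+\frac\hbar2(\nu\cdot w)w .
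\end{equation}
We write $\phi_\tau$ for their flow. For bounded $w$ and $\tau$ it is close to a free fall under the constant force $-\nu$.

Let $\E=E_0-H$. On the set $\{\E>0\}$ define
\[
\chi=\Big(\frac{\E}{U}\Big)^{1/\hbar}=\Big(1-\frac{\hbar|w|^2}{2}\Big)^{1/\hbar}\le e^{-|w|^2/2},
\qquad W=U^{-\frac1{2\hbar}-\frac{n+1}4}\mu^{-\frac{n-1}2}.
\]
Up to a constant factor, $dm=\chi W^{-2}dx\,dw$ is the Liouville measure multiplied by $\E^{1/\hbar}\,d\tau/dt$. Hence $dm$ is invariant under $\phi_\tau$. Moreover
\begin{equation}\label{weight}
\frac{d}{d\tau}\log W=\tfrac12\,\nu\cdot w+\hbar\Big(\tfrac{n+1}{4}\,\nu\cdot w-\tfrac{n-1}2\,d\mu(w)\Big).
\end{equation}

Call a non-singular orbit \emph{slow} if it contains a point with $|w|\le1$. The next lemma says that such an orbit is seen by the weight $\chi$ only once per period.

\begin{lemma}\label{once}
There is a constant $C$ such that $\oint\chi^{1/2}d\tau\le C$ on every slow orbit, for all small $\hbar$. Given $T\ge1$, if $\hbar$ is small enough then the set $\{|w|\le2T\}$ on a slow orbit is a single arc.
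\end{lemma}

\begin{proof}
Let the orbit have energy $-1/\ep$, and put $\delta=\ep\E<1$. In the variables of Section 3 the function
\[
N=\frac HV=\frac{|x|}{a(\ep x)-\ep|x|\,b(\ep x)}
\]
is smooth on the union of the $\Sigma_\ep$. We have $N\le1$, with equality exactly at rest points. There $N$ has a non-degenerate maximum along the orbit, because $\ddot V=-|\nabla V|^2$.

At a point with $|w|\le1$ we have $\ep|v|^2\le2\hbar$. So a slow orbit is uniformly close to an orbit through a rest point, and that orbit has only one rest point. By compactness there are $c,u_0>0$, independent of the slow orbit and of small $\hbar$, with the following properties. If $u=0$ at the maximum of $N$, then $N$ is strictly concave for $|u|\le u_0$, and $N\le1-cu^2$ for $|u|$ up to half a period.

Since $U-\E=|V|(1-N)$ and $|V|\ge1/\ep$, we get
\begin{equation}\label{quad}
U/\E\ge1+cu^2/\delta .
\end{equation}
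Next, $r|\nabla V|\le C|V|$ and $\ep|V|=1+\ep(U-\E)\le U/\E$. By (\ref{time}) this gives $d\tau\le C(\hbar\delta)^{-1/2}(U/\E)\,du$. For $\hbar\le1/4$ we substitute $u=\sqrt{\hbar\delta}\,s$ and obtain
\[
\oint\chi^{1/2}d\tau\le C\int_\R(1+c\hbar s^2)^{-1/(4\hbar)}ds\le C\int_\R\frac{ds}{1+cs^2/4}.
\]

The condition $|w|\le2T$ means $\E/U\ge1-2\hbar T^2$. For small $\hbar$ it implies $|u|\le u_0$, by (\ref{quad}). Along the orbit $\E/U$ is an increasing function of $N$, so concavity shows that the condition defines an arc.
\end{proof}

Fix a smooth function $\psi\ge0$ of $w$, depending only on $|w|$, with $\psi(0)=1$ and support in $|w|\le1$. For a function $\Gamma(x,w)$ put
\[
\I\Gamma(x,w)=\frac{\psi(w)}{W(x)}\oint W\Gamma\,d\tau,
\]
the integral being taken over the orbit through $(x,w)$. We write $\|\cdot\|$ for the norm of $L^2(dx\,dw)$.

\begin{lemma}\label{CS}
For small $\hbar$ we have $\|\I\Gamma\|^2\le C\int_{\E>0}\chi^{1/2}|\Gamma|^2\,dx\,dw$, where $C$ does not depend on $\hbar$.
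\end{lemma}

\begin{proof}
On the support of $\psi$ the function $\chi$ is bounded below. The Cauchy--Schwarz inequality and Lemma \ref{once} therefore give
\[
\|\I\Gamma\|^2\le C\int\psi^2\Big(\oint\chi^{-1/2}W^2|\Gamma|^2d\tau\Big)dm .
\]
By the invariance of $dm$, the last integral equals $\int\chi^{-1/2}W^2|\Gamma|^2\big(\oint\psi^2d\tau\big)dm$. Since $\psi^2\le C\chi^{1/2}$, Lemma \ref{once} bounds $\oint\psi^2d\tau$, and the claim follows.
\end{proof}

\section{Integrals Along the Orbits}

A \emph{field} will mean a function $\Phi(x,w)=A_x(w,w)+B(x)$, where $A$ is a symmetric tensor and $B$ is a scalar. We identify it with the section $(A,B)$ of a vector bundle over $\Omega$.

We use the semiclassical calculus on $(\Omega,\tilde g)$, with all estimates uniform over the charts. See \cite{Zworski} for the calculus and \cite{Shubin} for uniformity in bounded geometry. Let $S^k$ be the symbols with $|\partial_y^\beta\partial_\xi^\alpha a|\le C_{\alpha\beta}\jx^{k-|\alpha|}$, where $\jx=(1+|\xi|^2)^{1/2}$. Let $\Psi^k$ be the corresponding operators, with kernels supported near the diagonal, and let $\|\cdot\|_k$ be the Sobolev norm with weight $\langle\hbar D\rangle^k$. Covectors $\xi$ are read in a $\tilde g$-orthonormal frame, and $w$ and $\nu$ in the proportional $g$-orthonormal frame.

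Two standard facts are needed. Operators in $\Psi^k$ are bounded from $\|\cdot\|_{j+k}$ to $\|\cdot\|_j$, uniformly in $\hbar$. Also, if the symbol of $P\in\Psi^k$ agrees modulo $\hbar S^k$ with a Hermitian matrix that is at least $c\jx^k$, then G\aa rding's inequality $\operatorname{Re}\langle P\Phi,\Phi\rangle\ge\frac c2\|\Phi\|_{k/2}^2$ holds for small $\hbar$.

Some fields have integral zero for a trivial reason. For a vector field $Y$ let
\[
\D Y=W^{-1}\frac{d}{d\tau}\big(W\,Y\cdot w\big).
\]
By (\ref{slow}) and (\ref{weight}), $\D Y$ is a field, and $\D\in\Psi^1$ has the symbol
\begin{equation}\label{Dsymbol}
\D(\xi)Y=(\kappa\cdot w)(Y\cdot w)-Y\cdot\nu,\qquad \kappa=i\xi+\tfrac12\nu,
\end{equation}
modulo $O(\hbar)$. Here and below the dot is complex bilinear. Clearly $\I\D Y=0$ when $Y$ is smooth with compact support.

\begin{lemma}\label{symbol}
For $k(p,\tau)$ in the Schwartz space of $\R^n\times\R$ put
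\[
a_k(\xi)=\iint e^{i\tau p\cdot\xi}k(p,\tau)\,dp\,d\tau .
\]
The map $k\mapsto a_k$ is continuous into $S^{-1}$. Moreover, uniformly in the unit vector $\xi_0$,
\[
\lim_{s\to+\infty}s\,a_k(s\xi_0)=2\pi\int_{p\perp\xi_0}k(p,0)\,dp .
\]
\end{lemma}

\begin{proof}
We have $a_k(\xi)=\int\hat k(\tau\xi,\tau)\,d\tau$, where $\hat k$ is the Fourier transform in $p$. Hence
\[
|\partial_\xi^\alpha a_k|\le C\int|\tau|^{|\alpha|}\big(1+|\tau|\jx\big)^{-|\alpha|-2}d\tau\le C\jx^{-1-|\alpha|}.
\]
The limit follows by taking $s\tau$ as the variable of integration.
\end{proof}

\begin{lemma}\label{short}
Let $k(x,w,\tau)$ be supported in $|w|,|\tau|\le R$ and bounded in $C^\infty$, uniformly over the charts and in $\hbar$. Define
\[
\T\Phi(x,w)=\int k(x,w,\tau)\,\Phi(\phi_\tau(x,w))\,d\tau .
\]
For small $\hbar$ we have $\T^*\T\in\Psi^{-1}$, and so $\|\T\Phi\|\le C\|\Phi\|_{-1/2}$. This remains true, with the same $C$, if the term $-\nu$ in (\ref{slow}) is multiplied by a constant in $[0,1]$.

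If $k=k_0+O(\hbar)$ in $C^\infty$, then for the flow (\ref{slow}) the symbol of $\T^*\T$ is, modulo $\hbar S^{-1}$, the Hermitian form
\begin{equation}\label{frozen}
\Phi\mapsto\int\Big|\int k_0(x,w,\tau)\,e^{i\xi\cdot(\tau w-\tau^2\nu/2)}\,\Phi(w-\tau\nu)\,d\tau\Big|^2dw .
\end{equation}
\end{lemma}

\begin{proof}
Write $\|\T\Phi\|^2$ as an integral over $(x,w)$ and two times $\tau_1,\tau_2$. Take $\phi_{\tau_1}(x,w)$ and $\tau=\tau_2-\tau_1$ as new variables; the Jacobian is $1+O(\hbar)$. After integration in $\tau_1$ we find
\[
\T^*\T\Phi(x)=\iint k_1(x,w,\tau)\,\Phi(x(\tau))\,dw\,d\tau .
\]
Here $\Phi$ is regarded as a section, and $k_1$ is a matrix of the same class as $k$, with a larger $R$.

In a chart, $y(\tau)=y+\hbar\tau p$, where $p$ is the mean of $\hbar^{-1}dy/d\tau$ over $[0,\tau]$. It is a smooth function of $(y,w,\tau)$. Read in the frame at $y$, it equals $w-\tau\nu/2+O(\hbar)$ in $C^\infty$. So for small $\hbar$ we can replace $w$ by $p$ as the variable of integration. The operator becomes $\iint k_2(y,p,\tau)\Phi(y+\hbar\tau p)\,dp\,d\tau$, whose full symbol $a_{k_2(y,\cdot,\cdot)}(\xi)$ lies in $S^{-1}$ by Lemma \ref{symbol}. All these estimates are uniform in the constant multiplying $\nu$.

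Setting $\hbar=0$ in $k_2$ changes the symbol by an element of $\hbar S^{-1}$. It amounts to freezing the coefficients at $y$ and replacing the flow by free fall. The frozen operator commutes with translations, and Plancherel's formula shows that its symbol is (\ref{frozen}).
\end{proof}

Fix a smooth function $\eta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $T\ge1$ consider the form
\[
\sigma_T(\xi;\Phi)=\int\psi(w)^2\Big|\int\eta\Big(\frac{|w-\tau\nu|}{T}\Big)e^{\kappa\cdot(\tau w-\tau^2\nu/2)}\,\Phi(w-\tau\nu)\,d\tau\Big|^2dw .
\]
Let $\sigma_\infty$ be the same expression without the factor $\eta$.

\begin{lemma}\label{fall}
There is $c>0$ such that for all large $T$, all $\xi$ and all complex $\Phi=(A,B)$,
\[
\sigma_T(\xi;\Phi)+\jx^{-3}|\D(\xi)^*\Phi|^2\ge c\,\jx^{-1}|\Phi|^2 .
\]
\end{lemma}

\begin{proof}
Expand the square in $\sigma_T$, using times $\tau_1,\tau_2$. The phase is $\tau p\cdot\xi$, with $\tau=\tau_1-\tau_2$ and $p=w-(\tau_1+\tau_2)\nu/2$. The amplitude has compact support in $w$ and contains the factor $e^{-(\tau_1^2+\tau_2^2)/4}$. Integrating in $\tau_1+\tau_2$, we get $\sigma_T=a_{k_T}$, where $k_T\to k_\infty$ in the Schwartz space. By Lemma \ref{symbol} it is enough to prove the inequality for $T=\infty$.

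By the same lemma, $\jx\sigma_\infty$ extends continuously to the radial compactification of $\R^n$, and so does $\jx^{-1}\D(\xi)$. By compactness it suffices to show that, at each point, a null vector of the first lies in the range of the second.

Let $\xi$ be finite. Put $\beta=\kappa\cdot\nu$, so that $\operatorname{Re}\beta=\frac12$, and let $\Pi w=w-(\kappa\cdot w)\nu/\beta$. The inner integral in $\sigma_\infty$ is Gaussian, and it equals
\[
\sqrt{2\pi/\beta}\;e^{(\kappa\cdot w)^2/2\beta}\Big(A(\Pi w,\Pi w)+\frac{A(\nu,\nu)}{\beta}+B\Big).
\]
If $\sigma_\infty(\xi;\Phi)=0$, the polynomial in parentheses vanishes identically. Since $\Pi$ maps $\mathbb C^n$ onto the hyperplane $\kappa\cdot w=0$, we get $A(w,w)=(\kappa\cdot w)(Y\cdot w)$ for some $Y$. Then $B=-A(\nu,\nu)/\beta=-Y\cdot\nu$, that is, $\Phi=\D(\xi)Y$.

Now let $\xi$ be at infinity in the direction $\xi_0$. The function $k_\infty(p,0)$ is $|\Phi(p)|^2$ times a non-negative factor that is positive near $p=0$. So a null vector satisfies $\Phi(p)=0$ for all $p\perp\xi_0$. Hence $B=0$ and $A(w,w)=i(\xi_0\cdot w)(Y\cdot w)$ for some $Y$. This describes the range of the limit of $\jx^{-1}\D(\xi)$.
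\end{proof}

\begin{proposition}\label{estimate}
For all sufficiently small $\hbar$ and all fields $\Phi\in L^2(dx)$,
\[
\|\Phi\|_{-1/2}\le C\big(\|\I\Phi\|+\|\D^*\Phi\|_{-3/2}\big).
\]
\end{proposition}

\begin{proof}
By Lemma \ref{CS} all terms are continuous on $L^2$, so we may take $\Phi$ smooth with compact support. We will choose $T$ large and then $\hbar$ small. Put $\eta_1(s)=\eta(s/2)-\eta(s)$ and split
\[
\Phi=\eta(|w|/T)\Phi+\sum_{\lambda=T,2T,4T,\dots}\Phi_\lambda,\qquad \Phi_\lambda=\eta_1(|w|/\lambda)\Phi .
\]

\emph{The slow part.} Start from a point with $|w|\le1$. By (\ref{slow}) we have $w(\tau)=w-\tau\nu+O(\hbar)$ for $|\tau|\le2T+3$. So the orbit does not repeat itself in this interval, and $|w(\tau)|>2T$ when $2T+2\le|\tau|\le2T+3$. By Lemma \ref{once} the orbit has no other points with $|w|\le2T$. Therefore $\I(\eta(|w|/T)\Phi)=\T\Phi$, where $\T$ is as in Lemma \ref{short} with
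\[
k=\psi(w)\,\eta\big(|w(\tau)|/T\big)\,\frac{W(x(\tau))}{W(x)},\qquad|\tau|\le2T+3 .
\]
By (\ref{weight}) and (\ref{frozen}) the symbol of $\T^*\T$ is $\sigma_T$, modulo $\hbar S^{-1}$. Apply G\aa rding's inequality to $\T^*\T+\D\Lambda\D^*$, where $\Lambda\in\Psi^{-3}$ has symbol $\jx^{-3}$. Lemma \ref{fall} gives
\begin{equation}\label{near}
\tfrac c2\|\Phi\|_{-1/2}^2\le\|\T\Phi\|^2+C\|\D^*\Phi\|^2_{-3/2}
\end{equation}
for $\hbar<\hbar_0(T)$, with $c$ independent of $T$.

\emph{The fast part.} Fix a smooth function $\zeta$ with support in $[-1,1]$ and integral $1$. Put
\[
\Gamma_\lambda=W^{-1}\int\lambda\,\zeta(\lambda\tau)\,(W\Phi_\lambda)\circ\phi_\tau\,d\tau .
\]
Averaging along a closed orbit does not change the integral over it, so $\I\Phi_\lambda=\I\Gamma_\lambda$.

In the variables $w/\lambda$ and $\lambda\tau$, equations (\ref{slow}) and (\ref{weight}) keep their form, except that the force $-\nu$ becomes $-\nu/\lambda^2$. It follows that $\Gamma_\lambda$ is supported in $\lambda/2\le|w|\le8\lambda$, and that Lemma \ref{short} applies with $R=8$. The change of variables multiplies $A$ by $\lambda^2$ and $dw$ by $\lambda^n$. Hence
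\[
\|\Gamma_\lambda\|\le C\lambda^{2+n/2}\|\Phi\|_{-1/2},
\]
with $C$ independent of $\lambda$, $T$ and $\hbar$. On the support of $\Gamma_\lambda$ we have $\chi^{1/2}\le e^{-\lambda^2/16}$. Lemma \ref{CS} now gives
\[
\|\T\Phi\|\le\|\I\Phi\|+C\sum_\lambda\lambda^{2+n/2}e^{-\lambda^2/32}\,\|\Phi\|_{-1/2}.
\]
The sum tends to zero as $T\to\infty$. For large $T$ the last term can therefore be absorbed in (\ref{near}).
\end{proof}

\begin{theorem}\label{inject}
Let $E_0$ be admissible. Let $F=h(v,v)+h_0$, where the symmetric tensor $h$ and the function $h_0$ are continuous on $\overline\Omega_{E_0}$ and are $O(r^k)$ for every $k$. Suppose that $\oint F\,dt=0$ on all non-singular orbits in $\Omega_{E_0}$ with $H<E_0$. Then
\[
h=\tfrac12\mathcal L_Yg,\qquad h_0=-YV
\]
for a vector field $Y\in H^1_{\rm loc}(\Omega)$ such that $r^{-n}|Y|$ is square integrable near $o$.
\end{theorem}

\begin{proof}
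Define a field $\Phi$ by $F\,dt=W\Phi\,d\tau$. Then $\I\Phi=0$. For small $\hbar$ we have $\Phi\in L^2(dx)$. This holds near $o$ because $F$ vanishes to infinite order, and near $\partial\Omega_{E_0}$ because $W^{-1}$ contains the factor $U^{1/(2\hbar)}$.

By (\ref{Dsymbol}), $|\D(\xi)Y|\ge c\jx|Y|$. So G\aa rding's inequality gives $\|Y\|_1\le C\|\D Y\|_0$, and $\D:H^1\to L^2$ has closed range. By orthogonal projection,
\[
\Phi=\Phi_0+\D Y_0,\qquad Y_0\in H^1,\quad \D^*\Phi_0=0 .
\]
Smooth vector fields with compact support are dense in $H^1$, so $\I\D Y_0=0$ by Lemma \ref{CS}. Hence $\I\Phi_0=0$, and Proposition \ref{estimate} gives $\Phi_0=0$.

Thus $F=\frac d{dt}\langle Y,v\rangle$ with $Y=WY_0/\sqrt{\hbar U}$, which is the stated identity. The decay holds for small $\hbar$, because $W\le Cr^{1/(2\hbar)-n}$ near $o$.
\end{proof}

\section{Additional Integrals and the Equation of the Trajectory}

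We can now show that the angular momentum is conserved.

\begin{proposition}\label{symmetric}
If $E_0$ is admissible, then $\Omega_{E_0}$ is a ball on which $g=dr^2+f(r)^2d\sigma^2$ and $V=V(r)$.
\end{proposition}

\begin{proof}
By Proposition \ref{flat}, Theorem \ref{inject} applies to the torque (\ref{torque}). Write the resulting vector field as $Y=Y_r\partial_r+Y'$, with $Y'$ tangent to the spheres centered at $o$. By (\ref{gauge}) we have $(\mathcal L_Yg)(\partial_r,\cdot)=0$.

The radial component of this equation is $\partial_rY_r=0$. Since the well is star-shaped and $r^{-n}|Y|$ is square integrable near $o$, we get $Y_r=0$. The remaining components then say that $[\partial_r,Y']=0$. So the components of $Y'$ in polar coordinates do not depend on $r$, and on each ray $|Y'|$ is either zero or comparable to $r$. The decay gives $Y'=0$.

Hence $\mathcal L_Zg=0$ and $ZV=0$ for every infinitesimal rotation $Z$.
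\end{proof}

The next proposition is essentially known \cite{Darboux,Perlick,ZKF}. We include the short proof, because we need the conclusion on the whole well.

\begin{proposition}\label{standard}
If $E_0$ is admissible, then $\Omega_{E_0}$ is standard.
\end{proposition}

\begin{proof}
By Proposition \ref{symmetric} the orbits are planar and $G=f^2\dot\theta$ is constant. Let $\rho$ be an antiderivative of $-1/f^2$, so that $\rho\to+\infty$ at $o$. Put $q=f^{-2}$, and let primes denote derivatives in $\rho$. The equation of the trajectory is
\[
\frac12\Big(\frac{d\rho}{d\theta}\Big)^2+\mathcal V_G(\rho)=\frac{E}{G^2},\qquad \mathcal V_G=\frac q2+\frac V{G^2}.
\]
Near $o$ the function $f^3V_r/f_r=r+O(r^2)$ is increasing, and away from $o$ the derivative $V_r$ is bounded below. So for small $G>0$ the only critical point of $\mathcal V_G$ is a non-degenerate minimum, located at $r\sim G^2$.

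For such $G$ and for $E<E_0$, the period of $\rho(\theta)$ is continuous in $(E,G)$. It is a rational multiple of $2\pi$, because the orbits are closed, and so it is constant. The limit $\ep\to0$ shows that it equals $2\pi$. The expansion of the period for small oscillations \cite[\S28]{LL} then gives, at the minimum,
\[
\mathcal V_G''=1,\qquad 3\,\mathcal V_G''''=5\,(\mathcal V_G''')^2 .
\]

Let $k=-V'$, which tends to $1$ as $\rho\to\infty$, and let $\ell=q'/2k$. Then $\mathcal V_G'=k(\ell-G^{-2})$. Every large $\rho$ is the minimum for some small $G$, so the first condition gives $\ell'=1/k$ for large $\rho$. At the minimum it follows that
\[
\mathcal V_G'''=k'/k,\qquad \mathcal V_G''''=2k''/k-(k'/k)^2 .
\]
The second condition becomes $3kk''=4k'^2$, that is, $(k^{-1/3})''=0$. Since $k\to1$, we have $k=1$ and $q''=2$. After a translation of $\rho$,
\begin{equation}\label{bertrand}
q=\rho^2+K,\qquad V=c-\rho
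\end{equation}
for large $\rho$, with constants $K$ and $c$.

It remains to extend (\ref{bertrand}) to the whole well. A one-dimensional potential whose oscillations all have period $2\pi$ has width $2\sqrt{2s}$ at height $s$ above its minimum \cite[\S12]{LL}. For small $G$, the branch of $\mathcal V_G$ to the right of the minimum lies where (\ref{bertrand}) holds, and there it is the parabola $\frac12(\rho-G^{-2})^2+\mathrm{const}$. So the left branch belongs to the same parabola, up to the level $E_0/G^2$. Any given point of $\Omega$ is below that level for all small $G$. Comparing the terms with and without $G^{-2}$, we obtain (\ref{bertrand}) at that point.

Finally $d\rho/dr=-(\rho^2+K)$ and $\rho\to+\infty$ as $r\to0$. Thus $\rho=f_K'/f_K$, with the derivative now taken in $r$, and $f=f_K$.
\end{proof}

\section{Rigidity of the Kepler Problem}

We now return to the original problem. The following lemma allows us to pass from one well to a larger one.

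\begin{lemma}\label{continue}
Let $\Omega_{E_1}$ be standard with compact closure, where $E_1<\infty$. Then $E_1$ is regular. If for some $E>E_1$ the non-singular orbits in $\Omega_E$ with $H<E$ that are bounded are closed, then $\Omega_{E_0}$ is standard for some $E_0>E_1$.
\end{lemma}

\begin{proof}
The radius $R$ of the well is finite. Otherwise the well would be complete, hence closed in $M$, and not compact. Also $f_K(R)>0$, because $V$ is bounded above on the well.

By compactness the radial geodesics extend to $r=R$. At their endpoints $V$ is finite, and $\nabla V$ is a positive multiple of their velocity. So distinct geodesics have distinct endpoints. These are not conjugate to $o$, because $f_K(R)>0$. Hence $\exp_o$ embeds a slightly larger ball, and $E_1$ is regular.

Add a constant to $V$ so that $E_1<0$. The levels with energy at most $E_1$ are levels of (\ref{model}), so they are Keplerian. By Lemma \ref{open} some $E_0>E_1$ is admissible, and Proposition \ref{standard} applies.
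\end{proof}

\begin{theorem}\label{local}
Let $V$ have a Newtonian singularity at a point $o$ of a smooth Riemannian manifold of dimension $n\ge2$. Let $E_*\in\R$, and suppose that $\Omega_E$ has compact closure for all $E<E_*$. If all non-singular orbits in $\Omega_{E_*}$ with energy less than $E_*$ are closed, then $\Omega_{E_*}$ is a geodesic ball of constant curvature, and on it $V$ is the Kepler potential (\ref{model}).
\end{theorem}

\begin{proof}
By Lemma \ref{open} with $\ep_1=0$, all sufficiently negative energies are admissible. Their wells are standard by Proposition \ref{standard}. Let $E_1$ be the supremum of the $E\le E_*$ for which $\Omega_E$ is standard. Then $\Omega_{E_1}$ is standard, being an increasing union of standard wells. Lemma \ref{continue} excludes $E_1<E_*$.
\end{proof}

\begin{theorem}\label{global}
Let $(M,g)$ be a complete connected smooth Riemannian manifold of dimension $n\ge2$, and let $V$ be a potential with a Newtonian singularity. All bounded non-singular orbits are closed if and only if $M$ is a Euclidean space, a round sphere or a hyperbolic space, and $V$ is the Kepler potential (\ref{model}).
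\end{theorem}

\begin{proof}
The systems (\ref{model}) have the stated property. Conversely, Theorem \ref{local} shows that small wells are standard. The union $\Omega_\infty$ of all standard wells is a ball of some radius $R$ on which (\ref{model}) holds.

Suppose that $R<\infty$ and $f_K(R)>0$. Then $\Omega_\infty$ is the well of the finite energy $c-\gamma f_K'(R)/f_K(R)$, and its closure is compact by completeness. Lemma \ref{continue} produces a larger standard well, a contradiction.

If $K\le0$ it follows that $R=\infty$. Then $\Omega_\infty$ is open and complete, so it equals $M$. If $K>0$, then $\Omega_\infty$ is a round sphere with one point removed. Its closure in $M$ contains exactly one more point $o'$. Since $M\setminus\{o'\}$ is connected, it equals $\Omega_\infty$, and $M$ is the sphere.
\end{proof}

In particular, the potential $-1/|x|+b(x)$ on $\R^n$, with $b$ smooth, has all its bounded non-singular orbits closed only if $b$ is constant. On a three-dimensional manifold, an attracting fundamental solution of the Laplace--Beltrami equation has the form (\ref{newton}). So the orbits close to a gravitating point mass can all be closed only if the space around it has constant curvature.

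One energy level would not be enough. Let $\varrho$ be any smooth positive function equal to $1$ near $o$. Replacing $g$ by $\varrho g$ and $E-V$ by $(E-V)/\varrho$ does not change the Jacobi metric, and so it preserves the orbits of energy $E$.

\section{A Note About Orbifolds and Cones}

The surfaces considered in \cite{S09} have a conical point of angle $2\pi\beta$ at the center of attraction. It is shown there that the collision is block regularizable exactly when $2/\beta$ is a positive integer. This includes the orbifold points, where $1/\beta$ is an integer. At such points rigidity persists.

\begin{theorem}
Let $o$ be a point of a smooth Riemannian orbifold of dimension $n\ge2$, and suppose that in a uniformizing chart $V$ has a Newtonian singularity at $o$. If the non-singular orbits of sufficiently negative energy near $o$ are closed, then near $o$ the system is the quotient of (\ref{model}) by a finite group of isometries fixing $o$.
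\end{theorem}

\begin{proof}
The local group is finite, so a closed orbit lifts to closed orbits in the chart. Apply Theorem \ref{local} there.
\end{proof}

For a surface with local group $\mathbb Z_k$ and $K>0$, this is locally the Kepler problem of \cite{S09} with $\beta=1/k$.

Regularizability alone does not give rigidity. The metric $4|z|^2|dz|^2$ on $\mathbb C$ is a cone with $\beta=2$, and $r=|z|^2$. Consider on it the superintegrable potential
\[
V=-\frac{1+c\operatorname{Re}z}{|z|^2}
\]
(compare \cite{Fris}). Here $rV$ is smooth in the regularizing coordinate $z$ and equals $-1$ at the vertex. For $E<0$ the Jacobi metric is proportional to $(E|z|^2+c\operatorname{Re}z+1)|dz|^2$, which is that of a displaced isotropic oscillator. So all non-singular orbits of negative energy are closed, although $V$ is not symmetric for $c\neq0$. On this cone a Kepler orbit has two apocenters per period. Their contributions to the integral of the torque can cancel, and the analogues of Proposition \ref{flat} and Lemma \ref{once} fail. We do not know whether rigidity holds for the remaining rational values of $\beta$.

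\end{document}
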